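\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{exa}[thm]{Example}
\newtheorem{pbm}[thm]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ell}{\mathrm{Ell}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Kb}{K_*^{\bullet}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\Gm}{\Gamma}
\newcommand{\sm}{\sigma}
\newcommand{\ep}{\varepsilon}

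\title[Lifting finite group actions]{Lifting finite group actions from K-theory,
and the tracial Rokhlin property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{section}{-1}

\begin{abstract}
Blackadar asked whether every automorphism of order $m$ of the scaled dimension group of an
AF algebra is induced by an automorphism of order $m$. We prove that the answer is yes for
simple AF algebras, and that it is no in general, for every $m \geq 2$. More generally, an
action of a finite group $G$ on the Elliott invariant of a unital stably finite classifiable
C*-algebra $A$ lifts to $A$ if and only if the action on K-theory lifts to
$A \otimes \cO_\infty$. The lift can be given the same equivariant K-theory and, if $A$ has
tracial rank zero, the tracial Rokhlin property. Lifts therefore always exist when the Sylow
subgroups of $G$ are cyclic. They can fail to exist, for simple AF algebras and for Kirchberg
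algebras, whenever $G$ contains the quaternion group or $(\Z/p\Z)^3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an AF algebra, and let $\gamma$ be an automorphism of the scaled ordered group
$K_0(A)$ with $\gamma^m = \id$. In 10.11.3 of~\cite{Bl}, Blackadar asked whether $\gamma$
is induced by an automorphism $\alpha$ of $A$ with $\alpha^m = \id$. He also gave an
involution of a simple dimension group for which no lift can have an AF crossed product.
Phillips~\cite{Ph} lifted this involution, and showed that close relatives of it lift to
actions with the tracial Rokhlin property whose crossed products have torsion in $K_0$ or
nonzero $K_1$. Zhang \cite{Zh1, Zh2} extended this to involutions in certain split cases, and
to involutions of $K_1$ for simple AT algebras with real rank zero. For a finite group $G$ and
a classifiable algebra which absorbs $M_{|G|^\infty}$, lifts with the strict Rokhlin property
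are given in~\cite{BS} and in Corollary~9.14 of~\cite{CGSTW}.

For Kirchberg algebras in the UCT class, Katsura~\cite{Ka}, following \cite{BKP}
and~\cite{Sp}, solved the lifting problem for all groups with cyclic Sylow subgroups. The
discussion of Question~9.12 in~\cite{CGSTW} records as open both the case of cyclic groups and
simple unital AF algebras, and the case of general finite groups. Gardella~\cite{Ga} has
recently classified strongly outer actions on unital stably finite classifiable algebras. Our
concern is the complementary question of which actions exist. We prove the following.
\begin{itemize}
\item
An action of a finite group on the Elliott invariant of a unital stably finite classifiable
algebra $A$ lifts to $A$ as soon as its K-theory part is realized on some unital separable
nuclear algebra $B_0$ in the UCT class. The crossed products of $A$ and $B_0$ can be made to
have the same K-theory. If $A$ has tracial rank zero, the lift can be taken to have the tracial
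Rokhlin property. See Theorem~\ref{T:Main}.
\item
If the Sylow subgroups of $G$ are cyclic, then every action of $G$ on the invariant of a unital
classifiable algebra, or of a simple AF algebra, lifts. So Blackadar's question has a positive
answer for simple AF algebras. See Corollaries \ref{C:Sylow} and~\ref{C:AF}.
\item
Blackadar's question has a negative answer in general. For every nontrivial finite group, there
is an action on the dimension group of a unital AF algebra with finitely many ideals which does
not lift. See Theorem~\ref{T:Nonsimple}.
\item
If $G$ contains the quaternion group $Q_8$ or $(\Z/p\Z)^3$ for a prime $p$, then lifting fails
for a simple unital AF algebra, and also for a unital Kirchberg algebra. This answers the lifting
problem of~\cite{Ka}, and Question~9.12 of~\cite{CGSTW}, negatively for finite groups. See
Theorem~\ref{T:Groups}.
\end{itemize}
We do not determine exactly which finite groups always admit lifts to simple algebras. The
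remaining groups are described in Section~\ref{S:Q}.

Section~\ref{S:Pre} recalls the results we need. In Section~\ref{S:Model} we realize the given
K-theory on a continuous field over $[0,1]$. One step there uses point evaluations, as
in~\cite{Gd} and Example~4.1 of~\cite{Ph}. In Section~\ref{S:Lift} we make the field simple, by
an equivariant variant of the constructions in \cite{JS} and~\cite{RW}. Dimension drop algebras
built from $\ell^2(G)$ and $\C \oplus \ell^2(G)$ also occur in~\cite{GHV}.
Sections \ref{S:Non} and~\ref{S:Groups} contain the counterexamples, and can be read
independently of the three sections before them. They all come from one obstruction: for an
action of $\Z/p\Z$, under suitable hypotheses, the Tate cohomology of $K_0$ lifts functorially to
characteristic zero. The examples in Section~\ref{S:Groups} are analogous to Carlsson's
counterexample~\cite{Ca} to Steenrod's problem on equivariant Moore spaces.

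We write $\Z_m$ for $\Z/m\Z$, $\cZ$ for the Jiang--Su algebra, and $\cQ$ for the universal UHF
algebra. Traces are tracial states, and $T(A)$ is the set of them. A C*-algebra is
\emph{admissible} if it is separable, nuclear, and satisfies the UCT. It is \emph{classifiable}
if it is also unital, simple, and $\cZ$-stable. The Elliott invariant $\Ell(A)$ consists of
$K_0(A)$, $[1]$, $K_1(A)$, $T(A)$, and the pairing $\rho \colon K_0(A) \to \Aff(T(A))$.

\section{Classification and the Rokhlin property}\label{S:Pre}

Throughout, $G$ is a finite group of order $n$, and a \emph{$G$-algebra} is a C*-algebra with an
action of $G$. The algebras $\cZ$ and $\cQ$ carry the trivial action. For a finite dimensional
unitary representation $H$ of $G$, the algebra $\cL(H)$ carries the conjugation action. Set
$W = \ell^2(G)$ and $W^+ = \C \oplus W$. Set $\cQ_G = \cL(W)^{\otimes \infty} \otimes \cQ$. This
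is a copy of $\cQ$ whose action has the (strict) Rokhlin property.

We write $K_*^G(A) = K_*(C^*(G,A))$. We will compute the $G$-module $K_*$ and the group $K_*^G$
at the same time, and $\Kb$ stands for either one. All identifications respect the forgetful
map $K_*^G \to K_*$. In particular, we identify $\Kb(A \otimes \cL(H))$ with $\Kb(A)$ by Morita
equivalence. Admissibility is preserved by extensions, direct limits, tensor products, and Morita
equivalence, and we use this without comment.

The next theorem consists of Theorems A and~B and Corollary~C of~\cite{CGSTW}, together with the
usual intertwining argument. See that paper for the history and for the total invariant.

\begin{thm}\label{T:Class}
Let $E$ be unital and admissible, and let $A$ be classifiable and stably finite.
\begin{enumerate}
\item Every morphism $\Ell(E) \to \Ell(A)$ sending $T(A)$ to faithful traces is induced by a
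unital embedding.
\item Unital embeddings $E \to A$, up to approximate unitary equivalence, correspond bijectively
to morphisms of the total invariant sending $T(A)$ to faithful traces.
\item If $E$ is classifiable, every isomorphism of Elliott invariants, or of total invariants, is
induced by an isomorphism $E \to A$.
\end{enumerate}
\end{thm}

\begin{thm}\label{T:Rok}
Let $A$ and $D$ be separable unital C*-algebras.
\begin{enumerate}
\item (\cite{BS}.) If $D \cong D \otimes \cQ$, then every homomorphism from $G$ to
$\mathrm{Aut}(D)/\overline{\mathrm{Inn}}(D)$ lifts to an action with the Rokhlin property.
\item (Section~3 of~\cite{GS}; Theorem~3.5 of~\cite{Iz}.) Let $G$ act on $A$, and on $D$ with the
Rokhlin property. Let $\varphi \colon A \to D$ be a unital homomorphism such that
$g \circ \varphi$ and $\varphi \circ g$ are approximately unitarily equivalent for all $g$. Then
$\varphi$ is approximately unitarily equivalent to an equivariant homomorphism. This can be taken
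to be an isomorphism if $\varphi$ is one and both actions have the Rokhlin property.
\item (Theorem~3.13 of~\cite{Iz}.) If $D$ is simple and $G$ acts on $D$ with the Rokhlin
property, then the forgetful map is an isomorphism $K_*^G(D) \to K_*(D)^G$.
\end{enumerate}
\end{thm}

Call a $G$-algebra \emph{rational} if it is classifiable, stably finite, and $\cQ$-stable, and
the action has the Rokhlin property.

\begin{lem}\label{L:Rat}
Every action of $G$ on the Elliott invariant of a $\cQ$-stable stably finite classifiable algebra
lifts to an action with the Rokhlin property. Every equivariant morphism (isomorphism) between
the Elliott invariants of rational $G$-algebras is induced by an equivariant unital embedding
(isomorphism).
\end{lem}

\begin{proof}
For such an algebra $D$, K-theory with finite coefficients vanishes. So the total invariant
consists of $\Ell(D)$ and the extension
\[
0 \to \Aff(T(D))/\overline{\rho(K_0(D))} \to \overline{K}_1^{\mathrm{alg}}(D) \to K_1(D) \to 0
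\]
of rational vector spaces. Choosing a splitting extends an action on $\Ell(D)$ to the total
invariant. If $G$ acts on $D$, the splitting can be chosen equivariant, by averaging. So
equivariant morphisms and isomorphisms of Elliott invariants extend equivariantly to the total
invariants. Now apply Theorems \ref{T:Class} and~\ref{T:Rok}.
\end{proof}

We use two constructions repeatedly. First, if $\varphi \colon E \to F$ is any homomorphism
between $G$-algebras, then
\[
N(\varphi)(x) = \sum_{g \in G} g\big(\varphi(g^{-1}x)\big) \otimes e_{g,g}
\]
defines an equivariant homomorphism $E \to F \otimes \cL(W)$. Second, if $C_0$ and $C_1$ are
invariant unital subalgebras of a unital $G$-algebra $C$, set
\[
P(C_0, C, C_1) = \{ f \in C([0,1], C) \colon f(0) \in C_0,\ f(1) \in C_1 \}.
\]
If the difference map $\Kb(C_0) \oplus \Kb(C_1) \to \Kb(C)$ is surjective, then by the
Mayer--Vietoris sequence its kernel is $\Kb(P(C_0,C,C_1))$. For $\sm \in T(C)$, let
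$\widetilde{\sm}$ be the trace $f \mapsto \int_0^1 \sm(f(t))\,dt$. On $K_0$ it agrees with every
$\sm \circ \ev_t$, and it is faithful if $C$ is simple.

\section{A model over the interval}\label{S:Model}

\begin{ntn}\label{N:Data}
Fix a stably finite classifiable algebra $A$ and an action $\gamma$ of $G$ on $\Ell(A)$. Set
$T = T(A)$, $M_* = K_*(A)$, and $u = [1_A]$. Fix a unital admissible $G$-algebra $B_0$ and an
equivariant isomorphism $K_*(B_0) \cong M_*$ sending $[1]$ to $u$. By Lemma~\ref{L:Rat}, we can
make $D = A \otimes \cQ$ into a rational $G$-algebra with the action on $\Ell(D)$ coming from
$\gamma$. Let $r \colon M_* \to M_* \otimes \Q = K_*(D)$ be the canonical map.
\end{ntn}

We will construct a simple $G$-algebra with K-theory $K_*(D) \oplus M_*$, in which $M_0$ is
infinitesimal. A pullback will then cut this down to the graph of $r$.

\begin{lem}\label{L:RFD}
There is an admissible $G$-algebra $B$, with $\Kb(B) \cong \Kb(B_0)$, which has a separating
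sequence of finite dimensional representations, each homotopic to zero.
\end{lem}

\begin{proof}
The cone $C_0((0,1], B_0)$ is quasidiagonal~\cite{Vo}, so it has an embedding $\varphi$ in an
algebra $\prod_j M_{k(j)} / \bigoplus_j M_{k(j)}$. Then $x \mapsto (\varphi(g^{-1}x))_{g}$ is an
equivariant embedding in $\prod_j C(G, M_{k(j)}) / \bigoplus_j C(G, M_{k(j)})$. Let $R$ be the
preimage of its range in the product. Then $R$ is separable, nuclear, and residually finite
dimensional, and it maps equivariantly onto $B_0$. Let $J$ be the kernel. The algebra
$R' = \{ f \in C_0((0,1], R) \colon f(1) \in J \}$ is residually finite dimensional, and it maps
onto $C_0((0,1), B_0)$ with equivariantly contractible kernel $C_0((0,1], J)$. Take
$B = C_0(\R) \otimes R'$, with representations of the form $\ev_t \otimes \delta$.
\end{proof}

We identify $K_*(B)$ with $M_*$. Then $u$ is in the image of $K_0^G(B)$. Fix a countable dense
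invariant rational subspace $V \subset \Aff(T)$ containing $\rho(M_0)$. With the strict order, it
is a simple dimension group with state space $T$~\cite{EHS}.

\begin{lem}\label{L:AF}
There is a rational $G$-algebra $F$ with $K_0(F) = V$, $[1] = 1$, $K_1(F) = 0$, and $T(F) = T$,
which is the closure of an increasing union of invariant finite dimensional unital subalgebras
$F_k$, such that $G$ acts freely on the minimal central projections of each $F_k$.
\end{lem}

\begin{proof}
Let $X = \overline{\bigcup_k X_k}$ be the unital AF algebra with invariant $(V,1)$, with $X_k$
finite dimensional. By~\cite{El}, there are automorphisms $\theta_g$ of the $*$-algebra
$\bigcup_k X_k$ inducing the action of $g$ on $V$. We may assume
$\theta_g(X_k) \subset X_{k+1}$. The map $C(G,X) \to C(G, X \otimes M_n)$ sending $f$ to
$g \mapsto \mathrm{diag}\big(\theta_h(f(gh))\big)_{h \in G}$ is equivariant for translation. Use
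it to form $F = \varinjlim C(G, X \otimes M_n^{\otimes k})$, and set
$F_k = C(G, X_{2k} \otimes M_n^{\otimes k})$.

On $K_0$, each connecting map is the composite of $x \mapsto \sum_h h\,x(h)$, from $C(G,V)$ to
$V$, with $v \mapsto (g^{-1}v)_g$. These maps are positive and equivariant, and their composite in
the other order is multiplication by $n$. So $K_0(F) \cong V$ as ordered $G$-modules, and after
rescaling $[1] = 1$. Thus $F$ is simple and $\cQ$-stable with $T(F) = T$. Central projections of
the $F_k$ give the Rokhlin property.
\end{proof}

\begin{lem}\label{L:Good}
There is a simple unital admissible $G$-algebra $L$, containing $F$ unitally and equivariantly,
such that restriction identifies $T(L)$ with $T(F)$, such that
$\Kb(L) = \Kb(F) \oplus \Kb(B)$, and such that all traces vanish on the summand $K_0(B)$.
\end{lem}

\begin{proof}
Let $\delta_k \colon B \to M_{d(k)}$ be a sequence in which the zero representation on $\C$, and
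each representation from Lemma~\ref{L:RFD}, occurs infinitely often. Let $\delta_k^+$ be the
unital extension to $B^+$. We inductively pass to a subsequence of $(F_k)$, and choose faithful
unital covariant representations of $(F_k, G)$ on finite dimensional spaces $H_k$. Set
\[
E_k = F_k \otimes 1 + \cL(H_k) \otimes B \subset \cL(H_k) \otimes B^+,
\]
and let $q_k \colon E_k \to F_k$ be the quotient map.

Suppose $F_k$ and $H_k$ are given. Since $F$ is simple and infinite dimensional, we can choose
$F_{k+1}$ so that all partial multiplicities of $F_k$ in $F_{k+1}$ are as large as we like. Let
$z \in F_{k+1}$ be a central projection whose translates partition $1$. For large enough
multiplicities, there is an embedding $\mu \colon \cL(H_k) \otimes M_{d(k)} \to z F_{k+1}$ with
the following properties. The projection $\mu(1)$ commutes with $F_k$, and
$\mu(a \otimes 1) = \mu(1) a$ for $a \in F_k$. The projection $e_k = \sum_g g(\mu(1))$ has all
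traces less than $1/k$, and $a \mapsto (1 - e_k)a$ is injective on $F_k$. Define an equivariant
homomorphism $\lambda_k \colon E_k \to e_k F_{k+1} e_k$ by
\[
\lambda_k(x) = \sum_{g \in G} g \Big( \mu\big( (\id \otimes \delta_k^+)(g^{-1}x) \big) \Big).
\]
Then $\lambda_k(a) = e_k a$ for $a \in F_k$.

Because $G$ acts freely on the summands of $F_k$, every faithful covariant representation of
$(F_k,G)$ contains every irreducible one. So we can choose $H_{k+1}$ with
$\dim H_{k+1} > k \dim H_k$, together with a copy of the covariant representation $H_k$ in
$(1 - e_k)H_{k+1}$. For $a \in F_k$ and $b \in \cL(H_k) \otimes B$, set
\[
\Theta_k(a + b) = \lambda_k(a+b) + (1 - e_k)a + b \in E_{k+1}.
\]
This is a unital equivariant homomorphism which extends the inclusion $F_k \to F_{k+1}$. The
compression of $\Theta_k(x)$ to $H_k$ is $x$. Let $L = \varinjlim E_k$.

We have $\Kb(E_k) = \Kb(F_k) \oplus \Kb(B)$. The map $\Theta_k$ is the identity on the second
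summand, because $\lambda_k$ is equivariantly homotopic to zero on $\cL(H_k) \otimes B$. This
gives $\Kb(L)$.

Let $x \in E_k$ be nonzero. Choose $l \geq k$ with $(\id \otimes \delta_l^+)(x) \neq 0$. By the
compression property, the image $x' \in E_l$ of $x$ satisfies
$e_l \Theta_l(x') = \lambda_l(x') \neq 0$. So the ideal generated by $x$ meets the simple unital
subalgebra $F$. Hence $L$ is simple.

Finally, let $\tau \in T(E_{k+1})$, and let $x = a + b \in E_k$ have norm at most $1$. Then
$\|b\| \leq 2$, and
\[
|\tau(\Theta_k(x)) - \tau(q_k(x))| \leq 2\tau(e_k) + 2 \dim H_k / \dim H_{k+1} < 4/k.
\]
So $\tau(x) = \lim_l \tau(q_l(x))$ for all $\tau \in T(L)$ and $x \in \bigcup_k E_k$. Therefore
$\tau$ is determined by $\tau|_F$ and vanishes on $K_0(B)$. Conversely, for $\sm \in T(F)$, any
cluster point of the traces $\sm \circ q_l$ extends $\sm$ to $L$.
\end{proof}

\begin{lem}\label{L:Sum}
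There is a simple unital admissible $G$-algebra $A_0$ with $T(A_0) = T$ and
$\Kb(A_0) = \Kb(D) \oplus \Kb(B)$, such that $[1] = (r(u), u)$ and $\sm(x,m) = \sm(x)$ for
$\sm \in T$ and $(x,m) \in K_0(A_0)$.
\end{lem}

\begin{proof}
Let $F'$ be another copy of $F$. Lemma~\ref{L:Rat} gives equivariant unital embeddings $D \to F$
and $L \subset L \otimes \cQ_G \to F'$, which induce the identity on $T$, and which on $K_0$
induce $\rho$ and the projection $V \oplus M_0 \to V$. Regard
$D \subset F \subset L \subset F'$, and set $E = P(L, F', D)$.

The map $\Kb(L) \to \Kb(F')$ is bijective on $\Kb(F)$ and zero on $\Kb(B)$. For $K_*^G$ this
follows from Theorem~\ref{T:Rok}(3). Hence $\Kb(E) = \Kb(D) \oplus \Kb(B)$. The first summand
comes from the constant functions $D \subset E$, and the second is $\Kb(J)$ for
$J = \ker(\ev_1)$.

By Theorem~\ref{T:Class}(1), there is a unital embedding $\pi \colon E \to D$ with
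$\pi_* = (\ev_1)_*$ on $K_*$ and $\sm \circ \pi = \widetilde{\sm}$ for $\sm \in T$. Define
$\Theta \colon E \to E \otimes \cL(W^+)$ by $\Theta(f) = f \oplus N(\pi)(f)$, and let $A'$ be the
direct limit of the algebras $E \otimes \cL(W^+)^{\otimes k}$ under the maps $\Theta \otimes \id$.
The image of a nonzero element has a nonzero diagonal block in the simple unital subalgebra
$D \otimes \cL(W^+)^{\otimes k}$. So $A'$ is simple.

The map $N(\pi) \colon E \to D \otimes \cL(W)$ induces $n (\ev_1)_*$ on $K_*$, hence also on
$K_*^G$ by Theorem~\ref{T:Rok}(3). So $\Theta_*$ is multiplication by $n+1$ on the rational vector
space $\Kb(D)$ and the identity on $\Kb(B)$. Thus $\Kb(E) \to \Kb(A')$ is an isomorphism. On
traces, $\Theta$ induces
\[
\tau \mapsto \tfrac{1}{n+1}\, \tau + \tfrac{n}{n+1}\, \widetilde{\tau|_D}.
\]
This map preserves $\tau|_D$, and its iterates converge uniformly to
$\tau \mapsto \widetilde{\tau|_D}$. So $T(A') = T$, with $\sm$ restricting to $\widetilde{\sm}$
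on $E$.

Since $u$ is in the image of $K_0^G(J)$, there are a representation $H$ and an invariant
projection $e \in \cL(H) \otimes (J + \C 1)$ whose class in $K_0(E)$ is $(d[1_D], u)$ for some
integer $d \geq 1$. Set $A_0 = e(\cL(H) \otimes A')e$. It is equivariantly Morita equivalent to
$A'$, and every $\sm \in T$ takes the value $d$ on $[e]$. Normalizing traces, and dividing the
first coordinate of $\Kb$ by $d$, gives the stated identifications.
\end{proof}

\begin{prp}\label{P:Model}
There are a simple unital admissible $G$-algebra $C$, and invariant simple admissible unital
subalgebras $C_0, C_1 \subset C$, such that:
\begin{enumerate}
\item Restriction identifies $T(C)$ with $T(C_0)$ and $T(C_1)$, and $T(C) = T$.
\item There are unital homomorphisms $r_j \colon C \to C_j \otimes \cQ$, not necessarily
equivariant, with $r_j(a) = a \otimes 1$ for $a \in C_j$.
\item $E = P(C_0, C, C_1)$ satisfies $\Kb(E) \cong \Kb(B_0)$, with $[1_E] = u$ and
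$\widetilde{\sm}(m) = \sm(m)$ for $\sm \in T$ and $m \in M_0$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $U$ be the simple unital AF algebra with $K_0(U) = \Q^2$, strictly ordered by the first
coordinate, and $[1] = (1,1)$. Give it the trivial action. It has a unique trace and embeds
unitally in $\cQ$. The rational $G$-algebras $A_0 \otimes \cQ_G$ and $D \otimes U$ both have
K-theory $K_*(D)^2$, unit $(r(u), r(u))$, and trace space $T$, paired with the first coordinate.
By Lemma~\ref{L:Rat}, we may identify them with a single $G$-algebra $C$. Take
$C_0 = A_0 \otimes 1$ and $C_1 = D \otimes 1$. Then (1) and~(2) are clear.

Let $r$ also denote the map $K_*^G(B) \to M_*^G \to K_*(D)^G = K_*^G(D)$. The difference map
$\Kb(C_0) \oplus \Kb(C_1) \to \Kb(C)$ is then
\[
((x,m), y) \mapsto (x - y,\ r(m) - y).
\]
It is surjective, with kernel $\{ ((r(m), m), r(m)) \colon m \in \Kb(B) \}$. This proves~(3).
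\end{proof}

\section{Lifts to simple algebras}\label{S:Lift}

Call a homomorphism \emph{full} if the image of every nonzero element generates the codomain as an
ideal. We identify $T(E \otimes \cZ)$ with $T(E)$.

\begin{dfn}\label{D:Coll}
Let $T$ be a Choquet simplex with an action of $G$. A unital admissible $G$-algebra $E$ is
\emph{collapsible over $T$} if there are equivariant continuous affine maps $s \colon T \to T(E)$
and $b \colon T(E) \to T$ with $b \circ s = \id$, and a homotopy of unital homomorphisms
$\psi_v \colon E \to E \otimes \cZ$ for $v \in [0,1]$, not necessarily equivariant, such that:
\begin{enumerate}
\item $\psi_0(x) = x \otimes 1$ for all $x$, and $\psi_1$ is full.
\item $b \circ \psi_v^* = b$ for all $v$, and $\psi_1^* = s \circ b$.
\end{enumerate}
\end{dfn}

If $E$ is collapsible over $T$ and $X$ is collapsible over a point, then $E \otimes X$ is
collapsible over $T$, with $b(\tau) = b(\tau|_E)$. Indeed, tensor the two homotopies and use
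$\cZ \otimes \cZ \cong \cZ$. Condition~(1) holds because every nonzero ideal of $E \otimes X$
contains a nonzero elementary tensor. Condition~(2) holds because extreme traces of $E \otimes X$
are product traces.

\begin{lem}\label{L:Fold}
Let $C_0, C_1 \subset C$ be simple unital admissible $G$-algebras satisfying (1) and~(2) of
Proposition~\ref{P:Model}. Then $E = P(C_0,C,C_1)$ is collapsible over $T$, with
$s(\sm) = \widetilde{\sm}$.
\end{lem}

\begin{proof}
The extreme traces of $E$ have the form $\sm \circ \ev_t$. Given $h \in \Aff(T)$, there is a
selfadjoint $f \in E$ with $\sm(f(t)) = h(\sm)$ for all $\sm$ and $t$: interpolate linearly
between elements of $C_0$ and $C_1$ which represent $h$. So the formula $h(b(\tau)) = \tau(f)$
defines an equivariant continuous affine map $b$ with $b(\sm \circ \ev_t) = \sm$.

Let $Y = \{ y \in C(\R/2\Z, \cQ) \colon y(0) \in \C 1 \}$. Then $K_0(Y) = \Z[1]$. By
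Theorem~\ref{T:Class}(1), we may regard $Y$ as a unital subalgebra of $\cZ$ on which the trace is
given by normalized Lebesgue measure. Set $\Lambda(x) = \mathrm{dist}(x, 2\Z)$. For $f \in E$,
define a continuous function $\widehat{f} \colon \R \to C \otimes \cQ$ by
\[
\widehat{f}(x) = \begin{cases}
r_0(f(\Lambda(x))) & x \leq 0, \\
f(x) \otimes 1 & 0 \leq x \leq 1, \\
r_1(f(\Lambda(x))) & x \geq 1.
\end{cases}
\]
For $t \in [0,1]$ and $z \in \R/2\Z$, set
\[
\ell_v(t,z) = (1-v)t + v\big(3t - 2\Lambda(z + t)\big)
\qquad \text{and} \qquad
\psi_v(f)(t,z) = \widehat{f}(\ell_v(t,z)).
\]
We have $\ell_v(t,0) = t$, $\ell_v(0,z) \leq 0$, and $\ell_v(1,z) \geq 1$. Therefore
$\psi_v(f) \in E \otimes Y \subset E \otimes \cZ$. Clearly $\psi_0(f) = f \otimes 1$.

For $\sm \in T$, the trace $(\sm \otimes \tr) \circ r_j$ agrees with $\sm$ on $C_j$, so it equals
$\sm$. Hence
\[
\psi_v^*(\sm \circ \ev_t)(f) = \frac{1}{2} \int_0^2 \sm\big( f(\Lambda(\ell_v(t,z))) \big)\, dz.
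\]
This gives $b \circ \psi_v^* = b$. For fixed $t$, the map $z \mapsto \ell_1(t,z)$ sends normalized
Lebesgue measure to the uniform measure on an interval of length $2$, and $\Lambda$ sends that to
Lebesgue measure on $[0,1]$. So $\psi_1^* = s \circ b$. In particular, $\psi_1(f)(t) \neq 0$ for
all $t$ if $f \neq 0$. The fibers of $E \otimes \cZ$ over $[0,1]$ are simple, so $\psi_1$ is full.
\end{proof}

\begin{prp}\label{P:Simple}
Let $E$ be collapsible over $T$. Then there are a simple unital admissible $G$-algebra $E_\infty$,
an equivariant unital homomorphism $E \to E_\infty$ which is an isomorphism on $\Kb$, and an
equivariant identification $T(E_\infty) = T$ under which $\sm$ and $s(\sm)$ agree on $K_0(E)$.
\end{prp}

\begin{proof}
Let $I = P\big(\cL(W^+) \otimes 1,\ \cL(W^+ \otimes W),\ 1 \otimes \cL(W)\big)$. For any unital
$G$-algebra $X$, the difference map for $X \otimes I$ is $(x,y) \mapsto [W]x - [W^+]y$. Since
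$[W^+] = [W] + 1$, it is surjective, and its kernel consists of the pairs $([W^+]x, [W]x)$. So
$X \to X \otimes I$ is an isomorphism on $\Kb$, as is $X \to X \otimes \cZ$.

Set $E_1 = E$ and $E_{k+1} = E_k \otimes \cZ \otimes I$. The algebra $\cZ$ is trivially
collapsible over a point, and so is $I$ by Lemma~\ref{L:Fold}. So each $E_k$ is collapsible over
$T$, with maps $s_k$ and $b_k$ such that $b_{k+1}(\tau) = b_k(\tau|_{E_k})$.

Fix $k$, let $(\psi_v)$ be the homotopy for $E_k$, and set $\Psi_v = N(\psi_v)$. Thus
$\Psi_0(x) = x \otimes 1 \otimes 1_W$. Choose a path $(w_t)_{t \in [0,1]}$ of invariant unitaries
on $W \otimes W$ from $1$ to the flip. Using $W^+ \otimes W = W \oplus (W \otimes W)$, define
\[
\Theta_k(x)(t) = \Psi_t(x) \oplus w_t \big( \Psi_1(x) \otimes 1_W \big) w_t^*
\in E_k \otimes \cZ \otimes \cL(W^+ \otimes W).
\]
At $t = 0$ this is $\big((x \otimes 1) \oplus \Psi_1(x)\big) \otimes 1_W$, and at $t = 1$ it is
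$1_{W^+} \otimes \Psi_1(x)$. So $\Theta_k$ is an equivariant unital homomorphism
$E_k \to E_{k+1}$. Let $E_\infty = \varinjlim E_k$.

In each fiber over $[0,1]$, the element $\Theta_k(x)$ is unitarily equivalent to a block diagonal
matrix with $\psi_1(x)$ as one block. So $\Theta_k$ is full and $E_\infty$ is simple. Replacing
$\psi_t$ by $\psi_{vt}$ gives an equivariant homotopy from $x \mapsto x \otimes 1 \otimes 1$ to
$\Theta_k$. So $\Theta_k$ is an isomorphism on $\Kb$.

An extreme trace of $E_{k+1}$ is the product of some $\tau \in T(E_k)$ with the normalized trace
at some point $t$. Its pullback under $\Theta_k$ is
\[
\frac{n}{n+1}\, s_k(b_k(\tau)) + \frac{1}{n+1} \cdot \frac{1}{n}
\sum_{g \in G} (g \circ \psi_t \circ g^{-1})^*(\tau).
\]
It follows that $b_k \circ \Theta_k^* = b_{k+1}$, and that
$\Theta_k^* = \frac{n}{n+1} s_k \circ b_{k+1} + \frac{1}{n+1} \Xi_k$ for an affine map
$\Xi_k \colon T(E_{k+1}) \to T(E_k)$. By the Jordan decomposition, $\Xi_k$ does not increase norm
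distances. So $\Theta_k^*$ maps $b_{k+1}^{-1}(\sm)$ into $b_k^{-1}(\sm)$, and shrinks distances
there by a factor of at least $n+1$. The inverse limit of these nonempty compact sets is therefore
one point. Thus the $b_k$ induce an equivariant affine homeomorphism $T(E_\infty) \to T$. Finally,
since $\psi_0$ and $\psi_1$ are homotopic, every $\tau \in T(E)$ agrees with $s(b(\tau))$ on
$K_0(E)$.
\end{proof}

\begin{thm}\label{T:Main}
Let $G$ be a finite group, let $A$ be a stably finite classifiable C*-algebra, and let $\gamma$ be
an action of $G$ on $\Ell(A)$. Let $B_0$ be a unital admissible $G$-algebra such that
$(K_0(B_0), [1], K_1(B_0))$ is equivariantly isomorphic to $(K_0(A), [1], K_1(A))$. Then $\gamma$
is induced by an action $\alpha \colon G \to \mathrm{Aut}(A)$ such that:
\begin{enumerate}
\item $K_*(C^*(G, A, \alpha)) \cong K_*(C^*(G, B_0))$.
\item For every finite set $S \subset A$ and every $\ep > 0$, there are mutually orthogonal
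positive contractions $a_g \in A$ such that $\alpha_g(a_h) = a_{gh}$, $\|[a_g, x]\| < \ep$ for
$x \in S$, and $\tau\big(1 - \sum_g a_g\big) < \ep$ for $\tau \in T(A)$.
\end{enumerate}
If $A$ has tracial rank zero, then $\alpha$ has the tracial Rokhlin property.
\end{thm}

\begin{proof}
Apply Lemma~\ref{L:Fold} and Proposition~\ref{P:Simple} to the algebra $E$ of
Proposition~\ref{P:Model}. Let $G$ permute the factors of $\cZ^{\otimes G} \cong \cZ$. The unital
map $\C \to \cZ^{\otimes G}$ is a $KK^G$-equivalence, because $X \mapsto X^{\otimes G}$ takes
$KK$-equivalences to $KK^G$-equivalences (Section~2 of~\cite{CEKN}). So
$E_\infty \otimes (\cZ^{\otimes G})^{\otimes \infty}$ is classifiable, its Elliott invariant is
equivariantly isomorphic to $(\Ell(A), \gamma)$, and its equivariant K-theory is $K_*^G(B_0)$. By
Theorem~\ref{T:Class}(3), we can transport its action to an action $\alpha$ on $A$ which induces
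$\gamma$ and satisfies~(1).

For~(2), we may assume $n > 1$. Take a positive element of $\cZ$ with Lebesgue spectral
distribution on $[0,1]$, and let $y_g$ be its copies in $\cZ^{\otimes G}$. Let
$f \colon \R \to [0,1]$ be continuous, equal to $0$ on $(-\infty, 0]$, and equal to $1$ on
$[\delta, \infty)$. Set $a_g = f(y_g - \max_{h \neq g} y_h)$. For small $\delta$, these elements,
placed in a sufficiently distant tensor factor, satisfy~(2). By Lemma~1.8 of~\cite{Ph},
condition~(2) implies the tracial Rokhlin property for an infinite dimensional simple separable
unital algebra with tracial rank zero.
\end{proof}

In particular, $\gamma$ lifts to $A$ if and only if its K-theory part lifts to
$A \otimes \cO_\infty$. Theorem~3.5 of~\cite{Ka} states that, for a group with cyclic Sylow
subgroups, every action on $(K_0, [1], K_1)$ of a unital Kirchberg algebra in the UCT class lifts.
We obtain the following.

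\begin{cor}\label{C:Sylow}
Let $G$ be a finite group whose Sylow subgroups are cyclic. Then every action of $G$ on the
Elliott invariant of a classifiable algebra $A$ lifts to $A$. If $A$ has tracial rank zero, there
is a lift with the tracial Rokhlin property.
\end{cor}

\begin{cor}\label{C:AF}
Let $G$ be a finite group whose Sylow subgroups are cyclic, and let $A$ be a simple AF algebra, not
necessarily unital. Then every action of $G$ on the scaled ordered group $K_0(A)$ lifts to $A$.
\end{cor}

\begin{proof}
If $A$ is elementary, the action is trivial. Otherwise, choose an invariant order unit of
$K_0(A)$, taking $[1_A]$ if $A$ is unital. Let $A_1$ be the corresponding unital AF algebra. It is
classifiable, so the action lifts to an action $\alpha$ on $A_1$. This settles the unital case.

If $A$ is not unital, its scale $\Sigma$ is invariant, hereditary, and upward directed, and has no
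maximal element. We claim that, given $x \in \Sigma$ and an invariant $x_0 \in \Sigma$, there is
$y > 0$ with $x \leq x_0 + \sum_g gy \in \Sigma$. Choose $x' \in \Sigma$ strictly greater than
$x_0$ and all $gx$. Choose $x'' \in \Sigma$ strictly greater than all $gx'$. The average of the
functions $\rho(gx')$ lies strictly between $\rho(x)$ and $\rho(x'')$. The range of $\rho$ is
dense in $\Aff(T(A_1))$, so we can take $y$ with $n\rho(y)$ close to $\rho(x' - x_0)$. This proves
the claim.

By induction there are projections $p_k$ over $A_1$ such that the partial sums of
$\sum_k \sum_g g[p_k]$ lie in $\Sigma$ and are cofinal there. The invariant multiplier projection
$\bigoplus_k \sum_g \alpha_g(p_k) \otimes e_{g,g}$ cuts $A_1 \otimes \mathcal{K} \otimes \cL(W)$
down to an AF $G$-algebra with scale $\Sigma$. Now apply~\cite{El}.
\end{proof}

\begin{rmk}
Theorem~\ref{T:Main}(1) produces crossed products like those in Sections 3 and~4 of~\cite{Ph}. For
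example, let $L_0$ and $L_1$ be countable $\Z[\frac12]$-modules. By Section~4 of~\cite{Iz}, there
is an action of $\Z_2$ on $\cO_2$ whose crossed product has K-theory $L_*$. Take
$B_0 = A \oplus \cO_2$, with the trivial action on $A$. We find that every UHF algebra $A$ has an
action of $\Z_2$ with the tracial Rokhlin property whose crossed product has
$K_0 \cong K_0(A)^2 \oplus L_0$ and $K_1 \cong L_1$.
\end{rmk}

\section{Blackadar's question for nonsimple algebras}\label{S:Non}

Let $p$ be a prime, and let $\Gm$ be a cyclic group of order $p$ with generator $c$. Set
$\nu = 1 + c + \cdots + c^{p-1}$. For a $\Gm$-module $M$, the Tate groups are
\[
\hH^0(\Gm, M) = M^\Gm / \nu M \qquad \text{and} \qquad \hH^{-1}(\Gm, M) = \ker(\nu)/(1-c)M.
\]
They are naturally isomorphic to $H^j(\Gm,M)$ for $j > 0$ even and odd respectively. Call a
$\Gm$-algebra $B$ \emph{even} if $K_1(B) = 0$, $\hH^{-1}(\Gm, K_0(B)) = 0$, and
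$\hH^0(\Gm, K_0(B))$ is finite. Let $\zeta = e^{2\pi i/p}$, let $\varpi = 1 - \zeta$, and let $O$
be the $\varpi$-adic completion of $\Z[\zeta]$. It is a discrete valuation ring of characteristic
zero with residue field $\F_p$.

\begin{prp}\label{P:Phi}
There is a functor $\Phi$, from even $\Gm$-algebras and equivariant homomorphisms to finitely
generated free $O$-modules, with a natural isomorphism
\[
\Phi(B)/\varpi\Phi(B) \cong \hH^0(\Gm, K_0(B)).
\]
The automorphism $c$ of $B$ acts trivially on $\Phi(B)$.
\end{prp}

\begin{proof}
Set $M = K_0(B)$, and let $d$ be the dimension of $\hH^0(\Gm,M)$ over $\F_p$. Let $c$ act on the
unit sphere $S_k \subset \C^{k+1}$ as multiplication by $\zeta$. Set
$F_k = K_0^\Gm(C(S_k, B))$. This is a module over $R(\Gm) = \Z[\chi]/(\chi^p - 1)$, where $\chi$
is chosen so that the Euler class of $\C$ is $x = 1 - \chi$.

Since the action on $S_k$ is free, $F_k = K_0(C(S_k,B)^\Gm)$. The algebra $C(S_k,B)^\Gm$ consists
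of the sections of a flat bundle with fiber $B$ over the lens space $S_k/\Gm$. Filtering by
skeleta gives a spectral sequence (see~\cite{Sc}) converging to its K-theory, with $E_2$ term the
cohomology $H^j(S_k/\Gm; M)$ with local coefficients. As $K_1(B) = 0$, all differentials change
the parity of $j$. For $j \leq 2k$ these groups equal $H^j(\Gm, M)$, so they vanish for odd
$j \leq 2k$. The only possible differentials thus end in degree $2k+1$. These vanish too, by
naturality: the classes in degrees $j \leq 2k$ are restrictions from $S_{k+1}/\Gm$, where the
group in degree $2k+1$ is zero.

So $F_k$ has a filtration with quotients $H^0(\Gm,M), H^2(\Gm,M), \ldots, H^{2k}(\Gm,M)$,
compatible with restriction. Hence $F_k \to F_j$ is surjective for $j \leq k$, with kernel of
order $p^{d(k-j)}$. Also, $\ker(F_1 \to F_0) \cong \hH^0(\Gm,M)$ naturally.

We claim that $\ker(F_k \to F_j) = x^{j+1}F_k$ for $j \leq k$. The Euler class $x^{j+1}$ of
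$\C^{j+1}$ vanishes on $S_j$, which gives one inclusion and the case $j = k$. For $j < k$, write
$S_k \setminus S_j \cong \C^{j+1} \times S'$, where $S' \cong S_{k-j-1}$ is the unit sphere in the
last $k-j$ coordinates. By exactness and the equivariant Thom isomorphism, every element of the
kernel is the image of the product of the Thom class with some $y \in K_0^\Gm(C(S',B))$. By the
surjectivity just proved, $y$ extends to some $y' \in F_k$. The image in question is then
$x^{j+1}y'$. This proves the claim.

Set $\Phi_k = xF_k$. It is annihilated by $x^k$ and by $1 + \chi + \cdots + \chi^{p-1}$, so it is
a module over the local ring $O/\varpi^k$, which has order $p^k$. For $k \geq 1$ we have
$\Phi_k/x\Phi_k \cong \ker(F_1 \to F_0)$, so $\Phi_k$ is generated by $d$ elements. It has order
$p^{dk}$, so it is free of rank $d$. The maps $\Phi_{k+1} \to \Phi_k$ are surjective. Therefore
$\Phi(B) = \varprojlim \Phi_k$ is free of rank $d$ over $O$, with the required reduction.

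On $C(S_k,B)^\Gm$, the automorphism $c$ of $B$ acts as rotation of $S_k$ by $\zeta$. This is
homotopic to the identity through scalar rotations, which proves the last statement.
\end{proof}

We now encode the projective plane over $\F_p$ in the ideals of an AF algebra.

\begin{exa}\label{E:Plane}
Let $\Pi$ be the set of nonzero subspaces of $\F_p^3$, ordered by inclusion. For $x \in \Pi$,
choose a direct summand $Z_x$ of $\Z^3$ which reduces to $x$. Let $\Gm$ act trivially on $\Z^3$.
By induction on $\dim x$, we construct finitely generated free abelian groups $N_x$, compatible
actions of $\Gm$ on the groups $M_x = \bigoplus_{y \leq x} N_y$, and compatible equivariant maps
$f_x \colon M_x \to \Z^3$.

If $\dim x = 1$, take $M_x = N_x = Z_x$, with $f_x$ the inclusion. Otherwise, the data already
constructed give an action on $L = \bigoplus_{y < x} N_y$ and an equivariant map
$f \colon L \to \Z^3$. Write $f = f' + pf''$, with $f'$ and $f''$ equivariant and
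$f'(L) \subset Z_x$. For $\dim x = 3$, take $f'' = 0$. For $\dim x = 2$, this is possible because
$\Gm$ acts trivially on $L$ and $f(L)$ reduces into $x$. Set
\[
M_x = Z_x \oplus (\Z[\Gm] \otimes L)
\qquad \text{and} \qquad
f_x\Big(z, \sum_i c^i \otimes l_i\Big) = z + \sum_i f''(l_i),
\]
with the diagonal action on the tensor product. Embed $L$ in $M_x$ by
$l \mapsto (f'(l), \nu \otimes l)$. Then $f_x$ extends $f$. The embedding splits as a map of
groups, and we let $N_x$ be a complement.

Each $M_x$ is the sum of $Z_x$ and a free $\Z[\Gm]$-module. So $\hH^{-1}(\Gm, M_x) = 0$, and $f_x$
identifies $\hH^0(\Gm, M_x)$ with the subspace $x$ of $\hH^0(\Gm, \Z^3) = \F_p^3$, compatibly with
inclusions.

Now set $H = \bigoplus_{x \in \Pi} (\Q \oplus N_x)$. For $h = (h_x) \in H$, let $q_x(h)$ be the
rational coordinate of $h_x$. Declare $h \geq 0$ if $q_x(h) > 0$ for every maximal element $x$ of
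$\{ x \colon h_x \neq 0 \}$. Let $w$ be the element $1 \in \Q$ in the summand indexed by $\F_p^3$.
Let $\gamma$ be the automorphism of $H$ which is the identity on $\Q^\Pi$ and is $c$ on
$M_{\F_p^3} = \bigoplus_x N_x$.
\end{exa}

\begin{prp}\label{P:Plane}
In Example~\ref{E:Plane}, $(H, w)$ is the dimension group of a unital AF algebra $A$ with finitely
many ideals, and $\gamma$ is an automorphism of $(H,w)$ of order $p$. No automorphism $\alpha$ of
$A$ with $\alpha^p = \id$ induces $\gamma$.
\end{prp}

\begin{proof}
Each $\Q \oplus N_x$, strictly ordered by the first coordinate, is a dimension group. Let $H'$ be
$H$ with the direct sum of these orders. Define a group automorphism $S$ of $H'$, which is
positive, by $(Sh)_y = h_y + \big(\sum_{x > y} q_x(h),\, 0\big)$. Then
\[
q_y(S^k h) = \sum_{x \geq y} P_{y,x}(k)\, q_x(h),
\]
where $P_{y,x}$ is a polynomial of degree $\dim x - \dim y$ with positive leading coefficient. Let
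$h \geq 0$ in $H$. If the support of $h$ contains some $x \geq y$, then those of largest dimension
are maximal in the support, so $q_y(S^k h) > 0$ for large $k$. Otherwise $(S^k h)_y = 0$. Thus
$S^k h \geq 0$ in $H'$ for large $k$. Conversely, if $S^k h \geq 0$ in $H'$ for some $k$, then
$h \geq 0$ in $H$, since $(S^k h)_x = h_x$ when $x$ is maximal in the support of $h$. So
$H \cong \varinjlim (H', S)$ is a dimension group.

The element $w$ is an order unit, and the order ideals are the sums of the subgroups
$I_x = \bigoplus_{y \leq x} (\Q \oplus N_y)$. The map $\gamma$ preserves each $I_x$, hence
preserves the set of maximal elements of the support of any $h$. It also preserves all $q_x$. So
it is an order automorphism. It fixes $w$ and has order $p$.

Suppose $\alpha$ exists. It preserves the ideal $J_x$ corresponding to $I_x$, and $J_x$ is an even
$\Gm$-algebra with $\hH^0(\Gm, K_0(J_x)) = x$. By Proposition~\ref{P:Phi}, the map
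$\Phi(J_x) \to \Phi(A) \cong O^3$ is injective mod $\varpi$. So its image is a direct summand which
reduces to $x$. These summands respect inclusions. Let $K$ be the fraction field of $O$. We obtain
an injection of the projective plane over $\F_p$ in the projective plane over $K$, under which
three points are collinear if and only if their images are.

Von Staudt's classical construction shows that this is impossible. Call a point with given integer
coordinates \emph{good} if its image has the same coordinates. We may choose coordinates over $K$
so that $(1{:}0{:}0)$, $(0{:}1{:}0)$, $(0{:}0{:}1)$, and $(1{:}1{:}1)$ are good. Intersecting
lines shows that $(1{:}1{:}0)$ and $(0{:}1{:}1)$ are good. Suppose $(k{:}0{:}1)$ is good. The line
joining it to $(1{:}1{:}0)$ meets the line through $(1{:}0{:}0)$ and $(0{:}1{:}1)$ at
$(k+1{:}1{:}1)$. The line joining this point to $(0{:}1{:}0)$ meets the line through $(1{:}0{:}0)$
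and $(0{:}0{:}1)$ at $(k+1{:}0{:}1)$, which is therefore good. By induction,
$(p{:}0{:}1) = (0{:}0{:}1)$ over $K$, a contradiction.
\end{proof}

\begin{thm}\label{T:Nonsimple}
Let $G$ be a nontrivial finite group. There are a unital AF algebra with finitely many ideals, and
a faithful action of $G$ on its scaled dimension group, which is not induced by any action of $G$
on the algebra.
\end{thm}

\begin{proof}
Choose a subgroup $\Gm \subset G$ of prime order. Let $A$ be as in Proposition~\ref{P:Plane}. Give
the dimension group $\Z[G] \otimes_{\Z[\Gm]} H$ of $\bigoplus_{G/\Gm} A$ the induced action. It is
faithful because $\gamma \neq \id$. Under a lift, $\Gm$ would preserve the summand indexed by the
identity coset, and its action there would induce $\gamma$.
\end{proof}

\section{Simple algebras and noncyclic groups}\label{S:Groups}

Let $\Gm \subset G$ have order $p$, and let $B$ be a $G$-algebra which is even as a $\Gm$-algebra.
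By Proposition~\ref{P:Phi}, the representation of the centralizer of $\Gm$ on $\hH^0(\Gm, K_0(B))$
lifts to a representation over $O$ in which $\Gm$ acts trivially. We construct modules for which
this fails. The first lemma uses Kaledin's polynomial Witt vectors~\cite{Kl}, applied to
$V^{\otimes p}$. We include a proof.

\begin{lem}\label{L:Witt}
Let $V$ be a finite dimensional vector space over $\F_p$. There is a torsion free module $Y$ over
$\Gm \times \mathrm{GL}(V)$ such that $\hH^{-1}(\Gm, Y) = 0$ and $\hH^0(\Gm, Y) \cong V$ as
$\mathrm{GL}(V)$-modules.
\end{lem}

\begin{proof}
Let $X$ be a basis of $V$. For $m \geq 1$, the group $\Z_{p^{m+1}}$ acts on
$(\Z^X)^{\otimes p^{m+1}}$ by rotation. Let $H_m$ be its subgroup of index $p$, and let $Y_m$ be
the quotient of the $H_m$-invariants by the $H_m$-norms. Rotation by one step gives an action of
$\Gm$ on $Y_m$. The tensor power has as a basis the words $w$ of length $p^{m+1}$ in $X$. Let
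$k(w)$ be the order of the stabilizer of $w$ in $H_m$. Then $Y_m$ is the group of $H_m$-invariant
functions $y$ on words with $y(w) \in \Z/k(w)\Z$.

An endomorphism $f$ of $\Z^X$ acts on $Y_m$ through its tensor power. We claim that this action
depends only on $f$ mod $p$. If $f \equiv f'$, write $f^{\otimes p} = (f')^{\otimes p} + pD$, and
expand the $p^m$th tensor power. The difference of the two actions is $\sum_S p^{|S|} T_S$. Here
$S$ runs over the nonempty subsets of $H_m$, and $T_S$ has $D$ in the positions in $S$ and
$(f')^{\otimes p}$ elsewhere. The order of the stabilizer of $S$ is a power of $p$ which is at
most $|S|$, so it divides $p^{|S|}$. Thus the sum over the orbit of $S$ is a multiple of
$\sum_{h \in H_m} hT_Sh^{-1}$, which sends invariants to norms. This proves the claim. So
$\Gm \times \mathrm{GL}(V)$ acts on $Y_m$.

Let $w^p$ denote the word $w$ repeated $p$ times. Then $k(w^p) = p\,k(w)$, and all words $w'$ of
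length $p^{m+2}$ not of this form have $k(w') = 1$. Define $R \colon Y_{m+1} \to Y_m$ by
$(Ry)(w) = y(w^p)$ mod $k(w)$. This commutes with $\Gm$. Set $f(w,v) = \prod_i f_{w_i, v_i}$. To
see that $R$ commutes with $f$, we must check that for every $H_m$-orbit $\Omega$ of words,
\[
\sum_{v \in \Omega} f(w,v)^p \equiv \sum_{v \in \Omega} f(w,v) \pmod{k(w)}.
\]
Split $\Omega$ into orbits under the stabilizer of $w$. On an orbit with $k(w)/p^j$ elements,
$f(w,v)$ is constant and is a $p^j$th power, so $f(w,v)^p \equiv f(w,v)$ mod $p^j$. The congruence
follows.

Set $Y = \varprojlim Y_m$. It is a product of copies of the $p$-adic integers. The index set
consists of the sequences $\Z \to X$ with period a power of $p$, modulo shifts by multiples of
$p$. The group $\Gm$ acts on this set by the shift, and fixes only the constant sequences. So
$\hH^{-1}(\Gm,Y) = 0$, and evaluation mod $p$ at the constant sequences identifies $\hH^0(\Gm,Y)$
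with $\F_p^X = V$. This identification is equivariant, because the matrix coefficient of $f$
between constant words is $f_{x,x'}^{p^{m+1}} \equiv f_{x,x'}$ mod $p$.
\end{proof}

\begin{exa}\label{E:Rank3}
Let $G_0 = \Gm \times \Z_p^2$. Let $\mathbb{K}$ be the field with $p^{p+1}$ elements, and choose
$\lambda \in \mathbb{K} \setminus \F_p$. Let the generators of $\Z_p^2$ act on
$V = \mathbb{K}[t]/(t^p)$ as multiplication by $1 + t$ and $1 + \lambda t$. Every nontrivial
element acts as $1 + at + \cdots$ with $a \neq 0$. So $V$ is free over every subgroup of order $p$
of $\Z_p^2$, and $\dim_{\F_p} V = p(p+1)$.

Let $Y$ be as in Lemma~\ref{L:Witt}. There is a countable $G_0$-submodule $Y'$ with the same
groups $\hH^{-1}(\Gm, \cdot)$ and $\hH^0(\Gm, \cdot)$. To get one, start with representatives of
$\hH^0(\Gm,Y)$, and repeatedly adjoin translates, and preimages under $\nu$ and $1 - c$ of those
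elements which have them.

Let $\Gm' \neq \Gm$ be a subgroup of $G_0$ of order $p$, with generator $c'$ and norm element
$\nu'$. Let $(a,b)$ be $(\nu', 1 - c')$ or $(1 - c', \nu')$, and let $y \in Y'$ satisfy $by = 0$.
The annihilator of $a$ in $\Z[G_0]$ is generated by $b$. So $Y'$ embeds in
$(Y' \oplus \Z[G_0])/\Z[G_0](y, -a)$, where $y$ becomes a multiple of $a$. The quotient by $Y'$ is
$\Z[G_0]/(a)$, which is free over $\Z[\Gm]$. So the Tate groups of $\Gm$ are unchanged. Repeating
this countably often, we get a countable torsion free $G_0$-module $M'$ with the following
property.
\begin{itemize}
\item[$(*)$] $\hH^{-1}(\Gm, M') = 0$, $\hH^0(\Gm, M') \cong V$ as $G_0/\Gm$-modules, and both Tate
groups vanish for all other subgroups of $G_0$ of order $p$.
\end{itemize}
\end{exa}

\begin{exa}\label{E:Quat}
Let $p = 2$, $G_0 = Q_8$, and $\Gm = \{\pm 1\}$. Let $Q_8$ act by left multiplication on the ring
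$L$ of Hurwitz quaternions, and let $M'$ be the kernel of a surjection $\Z[Q_8]^2 \to L$. We have
$\hH^0(\Gm, L) = 0$ and $\hH^{-1}(\Gm, L) = L/2L$. By dimension shifting, $(*)$ holds with
$V = L/2L$.

The ideal $\mathfrak{p}$ of elements of even norm has index $4$ in $L$. Each of $i - 1$, $j - 1$,
and $k - 1$ annihilates $\mathfrak{p}/2L$ and maps $L/\mathfrak{p}$ bijectively to
$\mathfrak{p}/2L$. So, in $2 \times 2$ blocks and a suitable basis, $i$ and $j$ act on $V$ as
\[
\begin{pmatrix} 1 & 1 \\ 0 & 1 \end{pmatrix}
\qquad \text{and} \qquad
\begin{pmatrix} 1 & \omega \\ 0 & 1 \end{pmatrix},
\]
with $\omega$ and $1 + \omega$ invertible in $M_2(\F_2)$. It follows that $\tr(\omega) = 1$.

This representation of $Q_8/\Gm$ does not lift to $\Z/4\Z$. (Computations of this kind are known;
see Section~4 of~\cite{KM}.) Indeed, a lift would have generators $1 + n_1$ and $1 + n_2$, with
\[
n_s = \begin{pmatrix} 2a_s & b_s \\ 2c_s & 2d_s \end{pmatrix},
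\qquad b_1 \equiv 1, \quad b_2 \equiv \omega \pmod 2,
\]
satisfying $n_s^2 = 2n_s$ and $n_1n_2 = n_2n_1$. The upper right blocks give, mod $2$,
\[
a_1 + d_1 = 1, \qquad a_2\omega + \omega d_2 = \omega, \qquad a_1\omega + d_2 = a_2 + \omega d_1.
\]
The second equation implies $\tr(a_2) = \tr(d_2)$. The other two then imply $\tr(\omega) = 0$, a
contradiction.
\end{exa}

\begin{thm}\label{T:Groups}
Let $G$ be a finite group which contains $Q_8$, or $\Z_p^3$ for some prime $p$. There is a
countable torsion free $G$-module $M$ such that no $G$-algebra $B$ has $K_1(B) = 0$ and
$K_0(B) \cong \Q \oplus M$ as $G$-modules. Consequently, there are a simple unital AF algebra with
a unique trace, and a unital Kirchberg algebra in the UCT class, each with an action of $G$ on its
Elliott invariant which does not lift.
\end{thm}

\begin{proof}
Let $G_0 \subset G$, $\Gm$, $V$, and $M'$ be as in Example \ref{E:Rank3} or~\ref{E:Quat}. Set
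$M = \Z[G] \otimes_{\Z[G_0]} M'$, and let $N$ be the normalizer of $\Gm$ in $G$. A coset $gG_0$
contributes to the Tate groups of $\Gm$ only if $g^{-1}\Gm g \subset G_0$, and then, by~$(*)$,
only if $g \in N$. Therefore
\[
\hH^{-1}(\Gm, M) = 0 \qquad \text{and} \qquad
\hH^0(\Gm, M) \cong \mathrm{Ind}_{G_0/\Gm}^{N/\Gm} V.
\]
Suppose $B$ exists. It is an even $\Gm$-algebra. Let $P$ be a Sylow $p$-subgroup of $N$ containing
$G_0$. Then $P$ centralizes $\Gm$. So $P/\Gm$ acts on the free $O$-module $\Phi(B)$, and the
reduction mod $\varpi$ is the induced module above.

First let $G_0 = Q_8$. Then $\varpi = 2$, and $V$ is a direct summand of $\Phi(B)/2\Phi(B)$ as a
$G_0/\Gm$-module. Decompose $\Phi(B)/4\Phi(B)$ into blocks accordingly. The off diagonal blocks of
the action are divisible by $2$, so their products vanish. The diagonal block belonging to $V$ is
thus a lift of $V$ to $\Z/4\Z$, contradicting Example~\ref{E:Quat}.

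Now let $G_0 = \Z_p^3$. By the Mackey formula, $\Phi(B)/\varpi\Phi(B)$ is free over every subgroup
of order $p$ of $P/\Gm$, and hence over every cyclic subgroup $\langle g \rangle$. Lifting a basis
shows that $\Phi(B)$ is free over $O[\langle g \rangle]$. So the character of $\Phi(B)$ vanishes
at all nontrivial elements of $P/\Gm$, and $|P/\Gm|$ divides the rank of $\Phi(B)$. But this rank
is $[N : G_0]\, p(p+1)$, while $|P/\Gm|$ is $p^2$ times the $p$-part of $[N : G_0]$. This is a
contradiction.

For the last statement, let $A$ be the AF algebra with $K_0(A) = \Q \oplus M$, strictly ordered by
the first coordinate, and $[1] = (1,0)$. Use $A$ and $A \otimes \cO_\infty$.
\end{proof}

For this AF algebra $A$, automorphisms of $\Ell(A)$ and of the total invariant are the same thing,
since $K_0(A)$ is torsion free, $K_1(A) = 0$, and $\rho$ has dense range. So the example also
applies to the formulation in Question~9.12 of~\cite{CGSTW}.

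\section{Questions}\label{S:Q}

Say that a finite group has the \emph{lifting property} if all its actions on Elliott invariants of
classifiable algebras lift. By Theorem~\ref{T:Main}, it suffices to test this on Kirchberg
algebras. A $p$-group which does not contain $\Z_p^2$ is cyclic or generalized quaternion. So
Corollary~\ref{C:Sylow} and Theorem~\ref{T:Groups} show that a group with periodic cohomology has
the lifting property if and only if its Sylow subgroups are cyclic. The groups we leave undecided
are exactly those which contain $\Z_p^2$ for some prime $p$, but contain neither $Q_8$ nor
$\Z_q^3$ for any prime $q$.

\begin{pbm}
Which of these groups have the lifting property? In particular, does $\Z_p^2$ have it?
\end{pbm}

The counterexample in Proposition~\ref{P:Plane} has $2p^2 + 2p + 3$ primitive ideals, and the
incidence relations among them are essential to the proof.

\begin{pbm}
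For which finite $T_0$ spaces $X$ does Blackadar's question have a positive answer for all AF
algebras with primitive ideal space $X$?
\end{pbm}

\end{document}
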